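\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\uG}{\underline G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator*{\avg}{avg}

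\begin{document}

\title{Effective quantum unique ergodicity on hyperbolic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the quantum unique ergodicity conjecture for all Hecke--Maass cusp forms on congruence hyperbolic $4$-manifolds, compact or not, with an error term that is a negative power of the logarithm of the eigenvalue. The same estimate holds in every dimension $n\ge4$ for forms satisfying a weak averaged version of the Ramanujan conjecture.

The proof uses neither period formulas nor measure classification. We show that the Hecke returns to a set which is thin at several scales must almost preserve a tensor. We then use this tensor to build an amplifier which is insensitive to the size of its stabilizer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\phi$ be an $L^2$-normalized Laplace eigenfunction, with eigenvalue $\lambda$, on a compact negatively curved manifold. The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} predicts that $|\phi|^2d\!\vol$ approaches the uniform measure as $\lambda\to\infty$. For Hecke--Maass forms on congruence surfaces this is a theorem of Lindenstrauss \cite{Lin}, completed in the non-compact case by Soundararajan \cite{Sou}. Shem-Tov and Silberman \cite{STS1} extended it to quotients of $\HH^3$, using the measure classification of Einsiedler and Lindenstrauss \cite{EL}.

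In dimension $4$, Shem-Tov and Silberman \cite{STS2} showed that a limit measure is proportional to the volume unless it charges a totally geodesic hypersurface. Escape of mass was addressed by de Faveri and Shem-Tov \cite{dFS1}. The stabilizer $\SO(3,1)$ of a hypersurface is not tempered in $\SO(4,1)$, which puts it beyond the amplifiers of Marshall \cite{Mar}. In \cite{dFS2}, de Faveri and Shem-Tov got past this obstacle for the Pitale lifts \cite{Pit}, by exploiting a relation between their two Hecke eigenvalues. These lifts account for roughly $\lambda$ of the roughly $\lambda^2$ forms with eigenvalue up to $\lambda$. The general case is left open in \cite[Question 1]{dFS2}, where work in progress with Marshall is mentioned.

All of these results are qualitative. A rate valid for every form was obtained only recently, on the modular surface, where Huang \cite{Hua}, Thorner \cite{Tho} and Zenz \cite{Zen} independently saved a power of $\log\lambda$. The argument of \cite{Zen} rests on Watson's triple product formula and on the multiplicativity of Fourier coefficients. Neither is available on $\HH^4$.

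\begin{question}\label{q}
Does the mass of every Hecke--Maass cusp form on a congruence hyperbolic $4$-manifold equidistribute, and how fast?
\end{question}

\subsection{Beyond measure classification: non-concentration on thin sets}

We answer Question \ref{q} with a saving of a power of $\log\lambda$. To our knowledge, this is the first rate valid for all Hecke--Maass forms on a manifold of dimension greater than $3$.

Since the work of Bourgain and Lindenstrauss \cite{BL}, amplification has been used to bound the mass of tubes around algebraic sets, and measure classification has reduced QUE to such bounds. We apply amplification directly to the set of geodesics along which a test function has the wrong average. This set is a fractal of very small codimension, with no evident algebraic structure. The theory of expansion in groups supplies just enough structure for an amplifier to work.

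\subsection{Statement of results}

Let $n\ge4$ and let $F$ be a totally real field. Let $V$ be a quadratic space over $F$, of signature $(n,1)$ at one real place and positive definite at the others. Put $\uG=\SO(V)$, $G=\SO^+(n,1)$ and $G_F=\uG(F)\cap G$. Fix a compact open subgroup $K_f\subset\uG(\mathbb A_{F,f})$, and set
\[
\Gamma=G_F\cap K_f,\qquad X=\Gamma\backslash G .
\]
Both $X$ and $\Gamma\backslash\HH^n$ carry their uniform probability measures. For $n=4$, every arithmetic lattice is commensurable with such a $\Gamma$, and the quotient $\mathrm{SV}_2(\mathbb Z)\backslash\HH^4$ studied in \cite{dFS2} is of this form.

In \S\ref{s:primes} we fix a set $\cP$ of primes of $F$ of positive density. We write $\cP(L)$ for those of norm in $[L,2L]$. A \emph{Hecke--Maass cusp form} is a function $\phi$ on $\Gamma\backslash\HH^n$ with $\|\phi\|_2=1$, cuspidal if there are cusps, which is an eigenfunction of the Laplacian and of the Hecke algebras at all $\fp\in\cP$. We write $\|\psi\|_{\rm Lip}$ for the sum of $\sup|\psi|$ and the Lipschitz constant of $\psi$. All constants may depend on $V$ and $K_f$.

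\begin{theorem}[Effective QUE in dimension $4$]\label{t:main}
Let $n=4$. There is $\delta>0$ such that for every Hecke--Maass cusp form $\phi$ with eigenvalue $\lambda\ge2$, and every bounded Lipschitz function $\psi$ on $\Gamma\backslash\HH^4$,
\begin{equation}\label{e:main}
\Big|\int\psi|\phi|^2-\int\psi\Big|\ll\|\psi\|_{\rm Lip}(\log\lambda)^{-\delta}.
\end{equation}
\end{theorem}

In particular QUE holds, and no limit measure charges a proper submanifold. Approximating indicator functions by Lipschitz functions, we also get that the mass of a ball is asymptotic to its volume, uniformly for centers in a compact set and radii at least $(\log\lambda)^{-\delta/6}$.

The only property of the Hecke eigenvalues that we use is the following. Informally, a function is \emph{$M$-tame at $\fp$} if its value at a point can be recovered, with normalized coefficients at most $M$, from its Hecke translates in any single direction (Definition \ref{d:tame}). Consider the condition
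\begin{equation}\tag{$\mathrm R_A$}\label{e:R}
\begin{gathered}
\text{for every $L$ with $(\log\lambda)^A\le L\le\lambda$, the form $\phi$ is $(\log\lambda)^A$-tame}\\
\text{at no fewer than $L^{1/2}$ primes of $\cP(L)$.}
\end{gathered}
\end{equation}
A form which is tempered at $\fp$ is $2^{n+1}$-tame there, so \eqref{e:R} is a weak form of the Ramanujan conjecture. It is also satisfied by many non-tempered forms.

\begin{theorem}[All dimensions]\label{t:all}
Let $n\ge4$. There is $\delta>0$ such that, for every $A\ge1$, the bound \eqref{e:main} holds for all Hecke--Maass cusp forms on $\Gamma\backslash\HH^n$ satisfying \eqref{e:R}. The implied constant may depend on $A$.
\end{theorem}

In Appendix \ref{app} we verify \eqref{e:R} for every form of large eigenvalue when $n=4$, so Theorem \ref{t:main} follows from Theorem \ref{t:all}. The latter is deduced from the next result, in which the Laplacian plays no role.

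Fix a left-invariant Riemannian metric on $G$ which is also right $\SO(n)$-invariant. Let $B(r)$ be the ball of radius $r$ about the identity, and put $E_r=E\cdot B(r)$ for a subset $E$ of $X$ or $G$. Let $\hgt$ be the height in the cusps (\S\ref{s:cusps}), with $\hgt=1$ if $X$ is compact.

\begin{theorem}[Non-concentration]\label{t:tech}
There are $K\in\mathbb N$ and $\kappa>0$ with the following property. Let $L$ be large, let $\beta>0$, and put $T_j=(\log L)^{6^j}$. Let $E\subset X$ be a Borel set on which $\hgt\le L$, and assume that
\begin{enumerate}
\item[(T1)] $\vol(E_{\exp(-T_j)})\le\exp(-T_j^{1/3})$ for $1\le j\le K$;
\item[(T2)] for every $x\in X$ and every maximal unipotent subgroup $N\subset G$, the set of $u$ in the unit ball of $N$ with $xu\in E_{L^{-\kappa}}$ has measure at most $\beta$.
\end{enumerate}
If $f\in L^2(X)$ is $M$-tame at no fewer than $L^{1/2}$ primes of $\cP(L)$, then
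\[
\int_E|f|^2\ll M^2(\beta+L^{-\kappa})\|f\|_2^2 .
\]
\end{theorem}

\begin{remark}
We do not compute $\delta$, which depends on the exponents in a discretized product theorem. We are unable to verify \eqref{e:R} for general $n$. For $n=4$ the verification uses the weak transfer from $\SO(V)$ to $\GL_4$ \cite{Shi}. The one hypothesis of that paper, the weighted fundamental lemma, was recently proved by Halleck-Dub\'e \cite{HD}. Theorems \ref{t:all} and \ref{t:tech} do not use this input. Nor does the case of Pitale lifts, whose transfer is explicit.
\end{remark}

\subsection{Sketch of the proof}

\subsubsection{Thin sets carry an almost invariant tensor}
Consider a random walk along Hecke correspondences which stays inside $E$. One step carries only $O(\log L)$ bits of information. So, if $K$ is large, there are two consecutive scales in (T1) such that the steps are nearly independent of the position of the walker between these scales. This is a pigeonhole argument for entropy, in the spirit of \cite{Hoc,Tao}.

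If the walk escaped quickly from all proper subgroups, the method of Bourgain and Gamburd \cite{BG}, as developed in \cite{BdS,BISG}, would spread it out between the two scales. That contradicts (T1). From the failure of escape we construct, for each $x\in E$, a random symmetric tensor on $V$, such that two Hecke-related points of $E$ have the same tensor with probability at least $L^{-1/4}$.

\subsubsection{An amplifier pointing away from subgroups}
A tensor singles out a hypersurface of bad directions at each prime. If $y$ is reached from $x$ in a good direction, then $x$ can be recovered from $y$ and the tensor. This holds however large the stabilizer of the tensor is, so temperedness of subgroups never enters.

Tameness expresses $f(x)$ through the values of $f$ at such points $y$. The resulting operators depend on $x$ and do not belong to the Hecke algebra, but they are bounded. By (T2), those attached to different primes are almost orthogonal, and averaging over the primes gives Theorem \ref{t:tech}.

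\section{Reduction to non-concentration}\label{s:red}

Put $d=n-1$ and $D=\dim G$. Let $a\in G$ be such that $x\mapsto xa$ is the time-one frame flow. In this section $\psi$ is a real function on $\Gamma\backslash\HH^n$ with $\int\psi=0$ and $\|\psi\|_{\rm Lip}\le1$, which is no loss of generality. We write
\[
\psi_T(x)=\frac1T\sum_{0\le t<T}\psi(xa^t).
\]
We begin with a quantitative version of the microlocal lift of Silberman and Venkatesh \cite{SV}.

\begin{lemma}[Lift]\label{l:lift}
If $\lambda$ is large, the representation of $G$ generated by $\phi$ contains a smooth unit vector $\tilde\phi$ whose translates $\tilde\phi_t(x)=\tilde\phi(xa^{-t})$ satisfy
\[
\int\psi|\tilde\phi_t|^2=\int\psi|\phi|^2+O(\lambda^{-1/8}),\qquad \|\nabla\tilde\phi_t\|_2\ll\lambda^{1/2}\qquad(0\le t\le\sqrt{\log\lambda}).
\]
\end{lemma}

\begin{proof}
Write $\lambda=d^2/4+r^2$. The representation is the principal series $\pi$ on $L^2(S^{d})$, given by $\pi(g^{-1})u=J_g^{d/2+ir}\cdot u\circ g$, where $J_g$ is the conformal factor. The form $\phi$ corresponds to the constant function. Let $\Psi$ be the compression to $\pi$ of multiplication by $\psi$. It commutes with $\SO(n)$, so it acts on spherical harmonics of degree $k$ by a scalar $b_k\in[-1,1]$, and $b_0=\int\psi|\phi|^2$.

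For $Y$ in the complexified Lie algebra we have $\pi(Y)=irf_Y+D_Y$, where $f_Y$ is a linear function and $D_Y$ is a first order operator independent of $r$. Choose $Y$ with $f_Y(\theta)=\theta_1+i\theta_2$. The commutator $[\Psi,\pi(Y)]$ is the compression of $-Y\psi$, so it has norm $O(1)$. The harmonics $u_k=f_Y^k$ satisfy $\|u_{k+1}\|\asymp\|u_k\|$ and $\|D_Yu_k\|\ll(k+1)\|u_k\|$. Hence $|\langle\pi(Y)u_k,u_{k+1}\rangle|\gg r\|u_k\|^2$ for $k\le cr$, where $c>0$ is a small constant. It follows that $|b_{k+1}-b_k|\ll1/r$ in this range, and so $|b_k-b_0|\ll k/r$ for all $k$. Therefore
\[
\langle\Psi u,u\rangle=b_0+O(r^{-1}\|\nabla u\|_2)\qquad\text{whenever }\|u\|_2=1 .
\]
Let $\tilde\phi$ correspond to a normalized bump $u$ of width $r^{-1/2}$ at a fixed point of $a$. The gradient of $J_{a^t}$ vanishes at that point, so $\|\nabla\pi(a^{-t})u\|_2\ll e^{O(t)}r^{1/2}$. Both assertions follow.
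\end{proof}

\begin{lemma}[Large deviations]\label{l:ld}
There is $C_0\in\mathbb N$ such that for $m\in\mathbb N$, $T=C_0m^2$ and $0<\theta\le1$,
\[
\vol\{\psi_T\ge\theta\}\le2C_0m\exp(-\theta^2m/4).
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be a product of at most $m$ functions $\psi(xa^{t_i})$ with $t_i\ge0$. For $u$ in the stable horospherical group we have $\Phi(xu)=\Phi(x)+O(m|u|)$. In $\int\psi(xa^{-t})\Phi(x)\,dx$ we may therefore replace $\psi(xa^{-t})$ by the average of $\psi(xua^{-t})$ over $|u|\le e^{-t/2}$, with error $O(me^{-t/2})$. This average is a translate of the average of $\psi$ over a horospherical ball of radius $e^{t/2}$. The spectral gap of the Laplacian gives polynomial decay of the matrix coefficient of $\psi$, so the average has $L^2$-norm $O(e^{-ct})$ for some $0<c\le1/2$.

Put $s=C_0m$ and $\psi^{(i)}(x)=\psi(xa^{is})$ for $0\le i<m$. We have shown that every nonempty product of distinct $\psi^{(i)}$ has integral $O(me^{-cs})$. For large $C_0$ this gives $\int\prod_i(1+\frac\theta2\psi^{(i)})\le2$. Since $1+z\ge e^{z-z^2}$ for $|z|\le1/2$, the set where $\sum_i\psi^{(i)}\ge\theta m$ has measure at most $2\exp(-\theta^2m/4)$. Now split $[0,T)$ into its $s$ residue classes modulo $s$.
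\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
We use Theorem \ref{t:tech} and the bound for the mass in the cusps given in Proposition \ref{p:cusp}. We may assume that $\lambda$ is large. Put
\[
\delta=\frac1{24\cdot6^{K+1}},\quad\tau=\lfloor(\log\lambda)^\delta\rfloor,\quad L=\exp(\tau^{12}),\quad T'=C_0\tau^8,\quad T''=\tau^2T',
\]
and $T_*=T_{K+1}\le\sqrt{\log\lambda}$. After changing the sign of $\psi$ if necessary, it is enough to derive a contradiction from $\int\psi|\phi|^2\ge3/\tau$.

Let $\mu$ be the average of the measures $|\tilde\phi_t|^2dx$ over the integers $0\le t<T_*$. Thus the $\mu$-measure of a set is the mean, with respect to $|\tilde\phi|^2dx$, of the proportion of times $t<T_*$ at which $xa^t$ visits it. Let $E$ be the set of $x$ such that
\begin{enumerate}
\item[(a)] $\psi_T(x)\ge1/\tau$ for all $1\le T\le T_K$;
\item[(b)] $\psi_{T'}(xa^{-t})\ge1/\tau$ for some integer $t\in[T',T'']$;
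\item[(c)] $\hgt(x)\le e^{(n+2)\tau}$.
\end{enumerate}

\emph{The set $E$ has large mass.} We use the argument of Pliss's lemma. Move along an orbit segment of length $T_*$, advancing one step at a point which satisfies (a), and otherwise skipping an interval of length at most $T_K$ on which the average of $\psi$ is less than $1/\tau$. This shows that
\[
\mu(\psi)\le1/\tau+\mu\{x:\text{(a) holds}\}+T_K/T_* .
\]
By Lemma \ref{l:lift}, (a) holds on a set of mass at least $1/\tau$.

Two times at which (a) holds and (b) fails cannot differ by an element of $[T',T'']$. So any $T''$ consecutive times contain at most $T'$ such times, and these points have mass at most $2/\tau^2$. Finally, each $\tilde\phi_t$ is tame wherever $\phi$ is, because Hecke translation commutes with $G$. By \eqref{e:R} and Proposition \ref{p:cusp}, applied with $e^\tau$ in place of $L$, condition (c) fails on a set of mass $O((\log\lambda)^{2A+1}e^{-\tau/2})$. Hence
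\begin{equation}\label{e:lower}
\mu(E)\ge1/(2\tau).
\end{equation}

\emph{Condition \textup{(T1)}.} Take $m=\lfloor T_j^{2/5}\rfloor$ and $T=C_0m^2$. The function $\psi_T$ has Lipschitz constant $O(e^T)$, so $\psi_T\ge1/(2\tau)$ on $E_{\exp(-T_j)}$. Since $T_j\ge\tau^{72}$, Lemma \ref{l:ld} gives (T1).

\emph{Condition \textup{(T2)}.} Let $\zeta\in S^d$ be the point fixed by $N$. Suppose first that $\zeta$ is at distance at least $\pi/2$ from the attracting point of $a$, and let $Q$ be the stabilizer of that point. The product map $N\times Q\to G$ is injective, with Jacobian $\gg1$ on the product of the unit balls, uniformly in $\zeta$. Conjugation $q\mapsto a^{-t}qa^t$ does not expand $Q$ for $t\ge0$. Thus if $xu\in E_{L^{-\kappa}}$, then $\psi_{T'}(xuq)\ge1/(2\tau)$ for all $q\in Q\cap B(c/\tau)$, where $c>0$ is a small constant. If such a $u$ exists, then $g\mapsto xg$ has multiplicity $e^{O(\tau)}$ on bounded sets, by (c). So the set in (T2) has measure at most
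\[
e^{O(\tau)}\vol\{\psi_{T'}\ge1/(2\tau)\}\le e^{O(\tau)-\tau^2/16}.
\]
Otherwise $\zeta$ is at distance at least $\pi/2$ from the repelling point. The same argument then applies to each of the at most $T''$ averages in (b), since they involve only negative times. Thus (T2) holds with $\beta=e^{-\tau}$.

Applying Theorem \ref{t:tech} to each $\tilde\phi_t$ gives $\mu(E)\ll(\log\lambda)^{2A}e^{-\tau}$, contradicting \eqref{e:lower}.
\end{proof}

\section{Preliminaries}

\subsection{Primes and lattices}\label{s:primes}

Fix a lattice $\Lambda_0\subset V$ stable under $K_f$. Let $\cP$ be the set of primes generated by a totally positive element congruent to $1$ modulo a fixed, sufficiently divisible ideal. Then $|\cP(L)|\asymp L/\log L$ for large $L$. Each $\fp\in\cP$ is prime to $2(n+1)$, the space $V_\fp$ is split, and $\Lambda_{0,\fp}$ is self-dual, with stabilizer a direct factor of $K_f$. Strong approximation for $\mathrm{Spin}(V)$ gives $\uG(F_\fp)\subset G_FK_f$. We write $p$ and $q$ for the norms of primes $\fp$ and $\fq$.

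For a finite set $\cS\subset\cP$, let $\cB$ be the set of lattices in $V$ which are self-dual at the primes of $\cS$ and agree with $\Lambda_0$ elsewhere. Let $\Gamma_\cS$ be the group of $\gamma\in G_F$ which lie in $K_f$ away from $\cS$. It acts transitively on $\cB$, so
\[
X=\Gamma_\cS\backslash(G\times\cB).
\]
For fixed $g$, the map $\Lambda\mapsto[g,\Lambda]$ identifies $\cB$ with a subset of $X$, which we call a \emph{Hecke orbit}. Points of a Hecke orbit have a component at each prime of $\cS$, and these components can be changed independently. The orbit relation preserves the measure on $X$. Hence an operator given by a kernel on Hecke orbits has as its adjoint the conjugate transposed kernel, and Schur's test applies to it.

\subsection{Neighbors}

We use Kneser's neighbors. Let $\Lambda\subset V_\fp$ be self-dual, let $\mathcal O$ be the ring of integers of $F_\fp$, and let $\varpi$ be a uniformizer. Given a primitive isotropic $e\in\Lambda$, write $\Lambda=\mathcal Oe\oplus\mathcal Oe'\oplus\Lambda^\circ$, where $e,e'$ is a hyperbolic pair orthogonal to $\Lambda^\circ$. For $j\ge1$, the lattice
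\begin{equation}\label{e:nb}
\Lambda'=\mathcal O\varpi^{-j}e\oplus\mathcal O\varpi^{j}e'\oplus\Lambda^\circ
\end{equation}
is a \emph{$\fp^j$-neighbor} of $\Lambda$. It determines, and is determined by, the line spanned by $e$ modulo $\fp^j$. The relation is symmetric: $\Lambda$ is the neighbor of $\Lambda'$ attached to $\varpi^je'$.

The line $\ell$ spanned by $e$ modulo $\fp$ is the \emph{direction} of the neighbor. There are $\asymp p^d$ directions, each containing $p^{d(j-1)}$ neighbors. For $x\in X$, we write $S_{\fp,j}(x,\ell)$ for the set of its $\fp^j$-neighbors in the direction $\ell$. From now on $1\le j\le n+1$, and a \emph{step} is a passage to such a neighbor.

\subsection{Tensors}

Let $\cV$ be the countable set of $F$-lines in the space of self-adjoint endomorphisms of $V$ of trace zero. The group $G_F$ acts on $\cV$ by conjugation. An isotropic vector $w$ gives the element $v_w\in\cV$ spanned by $\langle\cdot,w\rangle w$.

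\begin{lemma}\label{l:fix}
If a subgroup $\Delta\subset G_F$ does not span $\mathrm{End}(V)$ over $F$, then it fixes an element of $\cV$.
\end{lemma}

\begin{proof}
Suppose $\Delta$ preserves a proper nonzero subspace $W$. If $W$ is nondegenerate, take the traceless part of the orthogonal projection onto $W$. Otherwise $W\cap W^\perp$ is an isotropic line $Fw$, and we take $v_w$.

If $V$ is irreducible, then by the density theorem the commutant of $\Delta$ is a division algebra larger than $F$. It is closed under adjoints, and we need only show that it has a non-scalar self-adjoint element. If it has none, it contains a skew element $J$ with $J^2=c\in F^\times$. Consider the indefinite real place. If $c>0$ there, the space is a sum of two totally isotropic eigenspaces. If $c<0$, it has an orthogonal complex structure. Both are impossible in signature $(n,1)$.
\end{proof}

\subsection{Cusps}\label{s:cusps}

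Suppose $X$ is not compact, so that $F=\mathbb Q$. Fix an $\SO(n)$-invariant norm on $V_\RR$, and put
\[
\hgt([g,\Lambda])=\max\{\|g^{-1}w\|^{-1}:w\in\Lambda\text{ primitive and isotropic}\}.
\]
We call a maximizing $w$ a \emph{cusp vector}. By reduction theory, each $x\in X$ has a representative $g\in G$ with $\|g\|\ll\hgt(x)$, and the map $g'\mapsto xg'$ has multiplicity $O(\hgt(x)^d)$ on any fixed bounded set. There is $Y_0$ such that at most one pair $\pm w$ satisfies $\|g^{-1}w\|\le1/Y_0$.

Let $z=[g,\Lambda]$ have height at least $Y_0$ and cusp vector $w$. Let $N_w$ be the maximal unipotent subgroup fixing $w$, written additively, and let $\Gamma_w$ be its intersection with the stabilizer of $\Lambda$ in $\Gamma_\cS$. The points $[ug,\Lambda]$, for $u\in N_w(\RR)/\Gamma_w$, form a flat torus through $z$. It is an orbit of $g^{-1}N_w(\RR)g$, and its period lattice has a basis of vectors of length $O(1/\hgt(z))$. These tori fiber the region $\hgt\ge Y_0$.

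\section{Hecke operators}

\subsection{Tame functions}

\begin{definition}\label{d:tame}
A function $f\in L^2(X)$ is \emph{$M$-tame at $\fp$} if there are complex numbers $c_{\fp,j}$, of modulus at most $M$, such that for almost every $x$ and every direction $\ell$ at $x$,
\begin{equation}\label{e:tame}
f(x)=\sum_{j=1}^{n+1}c_{\fp,j}\,p^{dj/2}\avg_{y\in S_{\fp,j}(x,\ell)}f(y).
\end{equation}
\end{definition}

Let $\phi$ be a Hecke eigenfunction. It generates an irreducible spherical representation $\pi_\fp$ of $\uG(F_\fp)$, with Satake parameters $\alpha_i^{\pm1}$, $1\le i\le\lfloor(n+1)/2\rfloor$. In the notation of \eqref{e:nb}, let $J$ be the stabilizer of $(\Lambda,\ell)$ and let $e_J$ be the projection onto $J$-fixed vectors. Let $t$ scale $e$ and $e'$ by $\varpi^{-1}$ and $\varpi$, and fix $\Lambda^\circ$. Consider the operator
\[
U=p^{d/2}e_J\pi_\fp(t)e_J\qquad\text{on }\pi_\fp^J .
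\]
By the Iwahori factorization, $U^j=p^{dj/2}e_J\pi_\fp(t^j)e_J$. Thus the normalized average in \eqref{e:tame} is $U^j\phi$. By \cite{Cas}, $U$ corresponds to the action of $t$ on the spherical vectors of the normalized Jacquet module. So its characteristic polynomial divides $\prod_i(Z-\alpha_i)(Z-\alpha_i^{-1})$. The Cayley--Hamilton theorem, in the form $\prod_\alpha(1-U/\alpha)=0$ with $\alpha$ running over the eigenvalues, gives the following.

\begin{lemma}\label{l:tame}
If $M_0\ge1$ and every eigenvalue of $U$ has modulus at least $1/M_0$, then $\phi$ is $(2M_0)^{n+1}$-tame at $\fp$.
\end{lemma}

\subsection{Generic directions}

Let $v\in\cV$ and let $\Lambda\subset V_\fp$ be self-dual. Scale a generator $b$ of $v$ so that $b\Lambda\subset\Lambda$ and $b\not\equiv0\bmod\fp$. A direction, spanned by $e$, is \emph{$v$-generic} if $\langle be,e\rangle$ is a unit. We use the same term for the neighbors in that direction.

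\begin{lemma}[Unique parents]\label{l:par}
All but a proportion $O(1/p)$ of the directions at a point are $v$-generic. Given $\fp$, $j$ and $v$, a point $y$ is a $v$-generic $\fp^j$-neighbor of at most one point.
\end{lemma}

We denote this point, when it exists, by $\pa_{\fp,j}(y,v)$. Its $\fp$-component depends only on $v$ and the $\fp$-component of $y$.

\begin{proof}
The reduction of $b$ is nonzero and traceless, hence not scalar. So $\langle be,e\rangle=0$ cuts out a proper subvariety of bounded degree in the absolutely irreducible quadric of directions. This gives the first claim.

If $\langle be,e\rangle$ is a unit, then on the lattice $\Lambda'$ of \eqref{e:nb} we have
\[
\varpi^{2j}b\equiv\langle be,e\rangle\,\langle\cdot,\varpi^je'\rangle\,\varpi^je'\pmod{\fp^j}.
\]
Thus $v$ and $\Lambda'$ determine the line spanned by $\varpi^je'$ modulo $\fp^j$, and this line determines $\Lambda$.
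\end{proof}

Suppose that $z=[g,\Lambda]$ has height at least $Y_0$ and cusp vector $w$. Its $v_w$-generic $p^j$-neighbors are those for which $\langle e,w\rangle$ is a unit. They are permuted simply transitively by $\Gamma_w/p^j\Gamma_w$. If $\Lambda'$ is one of them, then $p^jw$ is primitive in $\Lambda'$, and the generic neighbors form the grid
\begin{equation}\label{e:grid}
\{[ug,\Lambda']:u\in\Gamma_w/p^j\Gamma_w\}\ \subset\ \{[ug,\Lambda']:u\in N_w(\RR)/p^j\Gamma_w\}.
\end{equation}
The set on the right is a closed orbit of $g^{-1}N_w(\RR)g$, and the grid has mesh $O(1/\hgt(z))$.

\subsection{Mass in the cusps}

The next bound, like those of \cite{Sou,dFS1}, comes from divisibility of Fourier frequencies. The proof is short because we can afford a logarithmic loss.

\begin{proposition}\label{p:cusp}
Let $X$ be non-compact and $L$ large. Let $f$ be a smooth cuspidal function with $\|f\|_2=1$ which is $M$-tame at no fewer than $L^{1/2}$ primes of $\cP(L)$. Then
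\[
\int_{\hgt\ge L^{n+2}}|f|^2\ll M^2L^{-1/2}\log(2+\|\nabla f\|_2).
\]
\end{proposition}

\begin{proof}
On the region $\hgt\ge Y_0$, let $A_m$ be the operator of averaging over translations by the $m$-torsion points of the tori of \S\ref{s:cusps}. It is the orthogonal projection onto the frequencies $\nu\in\mathbb Z^d$ divisible by $m$.

Let $z$ have height at least $L^{n+2}$ and cusp vector $w$, and let $y$ be one of its $p^{dj}$ generic $p^j$-neighbors. Then $\hgt(y)=\hgt(z)/p^j\ge Y_0$, with cusp vector $p^jw$. So $y$ determines $v_w$, and hence $z$. By \eqref{e:grid}, the average of $f$ over the generic neighbors of $z$ equals $A_{p^j}f(y)$. Averaging \eqref{e:tame} over the generic directions, we obtain for each tame prime $p$
\[
\int_{\hgt\ge L^{n+2}}|f|^2\ll M^2\sum_j\|A_{p^j}f\|_2^2\ll M^2\|A_pf\|_2^2 .
\]
Let $f_\nu$ be the Fourier components of $f$ on $\hgt\ge Y_0$. Then $f_0=0$ and $\sum_\nu|\nu|^2\|f_\nu\|_2^2\ll\|\nabla f\|_2^2$. By Jensen's inequality,
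\[
\sum_p\|A_pf\|_2^2\ll\sum_{\nu\ne0}\log(2|\nu|)\,\|f_\nu\|_2^2\ll\log(2+\|\nabla f\|_2).
\]
Summing over the tame primes completes the proof.
\end{proof}

\subsection{Counting Hecke translates}

\begin{lemma}\label{l:sparse}
If $\kappa>0$ is small enough, $L$ is large and $E$ satisfies \textup{(T2)}, then for every $z\in X$ and $\fp\in\cP(L)$, the proportion of the $\fp^j$-neighbors of $z$ lying in $E$ is $O(\beta+L^{-\kappa})$.
\end{lemma}

\begin{proof}
Put $\rho=L^{-\kappa}$. By (T2) and Fubini's theorem, $E_\rho$ has relative measure $O(\beta)$ in $X$, and also in every compact orbit of a maximal unipotent subgroup.

If $\hgt(z)>\rho^{-2}$, then all but a proportion $O(1/p)$ of the neighbors lie in the grid \eqref{e:grid}, which has mesh $O(\rho^2)$. Each grid point in $E$ has its whole grid cell in $E_\rho$, and the claim follows.

Suppose $\hgt(z)\le\rho^{-2}$, and let $\mathcal T$ be the operator of averaging over $\fp^j$-neighbors. The group $\uG(F_\fp)$ is split of rank at least $2$. By strong approximation and Oh's bounds for matrix coefficients \cite{Oh}, $\mathcal T$ has norm $O(L^{-c})$ on functions of mean zero, for a fixed $c>0$. We have $\mathcal T1_E(z)\le\mathcal T1_{E_\rho}(zg)$ for $g\in B(\rho)$. Averaging over $g$ and using Cauchy--Schwarz gives
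\[
\mathcal T1_E(z)\le\vol(E_\rho)+O(L^{-c}\rho^{-d-D/2}),
\]
which is acceptable for small $\kappa$.
\end{proof}

\section{Expansion of small sets}

Fix a basis of $V$. The \emph{complexity} $\cx(\gamma)$ of $\gamma\in G_F$ is the least positive integer clearing the denominators of $\gamma^{\pm1}$, multiplied by the largest operator norm of $\gamma^{\pm1}$ at a real place. It is submultiplicative. For $R\ge2$ there are at most $R^{O(1)}$ elements of complexity at most $R$. View $(n+1)^2$ such elements as vectors in $\mathrm{End}(V)$. By the product formula, their determinant is either zero or at least $R^{-O(1)}$ in absolute value at each real place.

For a measure $\sigma$ on $G_F$, let $\|\sigma\|_\cV$ be its operator norm on $\ell^2(\cV)$. Let $P_h$ be the $L^1$-normalized indicator function of the $h$-ball about the identity of $G$, for the Hilbert--Schmidt norm in the adjoint representation. We use two results of Boutonnet, Ioana and Salehi Golsefidy \cite[Lemma 4.1 and Theorem 5.1]{BISG}, which we need only for bounded supports. The first extends \cite[Lemma 2.5]{BdS}.

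\smallskip
\noindent\textbf{Flattening.} \emph{For all $\alpha,\kappa_0>0$ there is $\kappa_1>0$ such that the following holds for small $h$. Let $\mu$ be a symmetric probability measure on $B(1)$ with $\|\mu*P_h\|_2\ge h^{-\alpha}$. Suppose $\mu*\mu(H_\rho)\le h^{-\kappa_1}\rho^{\kappa_0}$ for all $\rho\ge h$ and all proper closed connected subgroups $H\subset G$. Then $\|\mu*\mu*P_h\|_2\le h^{\kappa_1}\|\mu*P_h\|_2$.}

\smallskip
\noindent\textbf{Mixing.} \emph{There is $\theta\in(0,1]$ such that $\|f_1*f_2\|_2\ll\|f_1\|_2(\|P_h*f_2\|_2+h)^\theta$ whenever $0<h<1$, the functions $f_1,f_2$ are supported in $B(1)$, and $\|f_2\|_2\le2$.}

\begin{proposition}\label{p:exp}
For every $A_1\ge1$ there is $c>0$ such that the following holds when $\eps=e^{-T}$ is small. Let $\sigma$ be a symmetric probability measure on $G_F\cap B(\eps^{1/2})$, supported on elements of complexity at most $\eps^{-A_1}$, with $\|\sigma\|_\cV\le\eps$. Let $f\in L^2(G)$ be supported in a subset of $B(\eps^{1/2})$ of measure at most $\exp(-T^{4/3})$, and suppose that $\|P_h*f-f\|_2\le\eps\|f\|_2$ for all $h\le\exp(-T^7)$. Then
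\[
\|\sigma*f\|_2\le\eps^c\|f\|_2 .
\]
\end{proposition}

\begin{proof}
Constants may depend on $A_1$. We only use convolution powers $\sigma^{*m}$ with $m\le T^9$, and these are supported in $B(1/2)$.

\emph{Escape from subgroups.} A proper closed connected subgroup $H$ acts reducibly on $\RR^{n,1}$, by Di Scala and Olmos \cite{DO}. It therefore lies in a linear hyperplane of $\mathrm{End}(\RR^{n,1})$. Let $\Xi$ be the part of the support of $\sigma^{*2k}$ in $H_\rho$. Words of length at most $(n+1)^2$ in $\Xi\cup\Xi^{-1}$ have complexity $\eps^{-O(k)}$ and lie within $O(\rho)$ of the hyperplane. If $\rho\le\eps^{Ck}$ with $C$ large, all their determinants vanish, so they do not span $\mathrm{End}(V)$. Longer words do not increase the span. By Lemma \ref{l:fix}, $\Xi$ fixes some $v\in\cV$, and so
\[
\sigma^{*2k}(H_\rho)\le\langle\sigma^{*2k}1_v,1_v\rangle\le\eps^{2k}.
\]
For $m\ge k$ we have $\sigma^{*m}(H_\rho)\le\sup_{g\in B(1)}\sigma^{*k}(gH_\rho)\le\sigma^{*2k}(H_{O(\rho)})^{1/2}$. After increasing $C$, it follows that $\sigma^{*m}(H_\rho)\le\eps^k$ whenever $\rho\le\eps^{Ck}$ and $m\ge k$. Choosing $k$ in terms of $\rho$ gives
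\begin{equation}\label{e:escape}
\sigma^{*m}(H_\rho)\le\eps^{-1}\rho^{1/C}\qquad\text{for }\rho\ge\eps^m .
\end{equation}

\emph{Flattening.} Take $\alpha=\theta/12$ and $\kappa_0=1/C$, and put $h_0=\eps^{1+1/\kappa_1}$. Let $\exp(-T^8)\le h\le h_0$. By \eqref{e:escape}, the hypothesis on subgroups holds for all $\sigma^{*m}$ with $m\ge\log h/\log\eps$. Start from the trivial bound $\|\sigma^{*m}*P_h\|_2\ll h^{-D/2}$, and double $m$ a bounded number of times. We find $m\ll\log h/\log\eps$ with
\begin{equation}\label{e:flat}
\|\sigma^{*m}*P_h\|_2\le h^{-\theta/12}.
\end{equation}

\emph{Conclusion.} Normalize $\|f\|_2=1$. Put $h_{i+1}=h_i^2$, stopping at the first index $I\ll\log T$ with $h_I\le\exp(-T^7)$. Up to an error of norm at most $\eps$,
\[
f=P_{h_0}*f+\sum_{i<I}f_i,\qquad f_i=(P_{h_{i+1}}-P_{h_i})*f .
\]
Since $f$ has small support, $\|P_{h_0}*f\|_2\le\|P_{h_0}\|_2\|f\|_1\le\eps$.

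Fix $i$ and write $h=h_i$. For $h'\le h''$ we have $\|P_{h'}*P_{h''}-P_{h''}\|_1\ll h'/h''$, and likewise with the factors reversed. Hence $\|P_{\sqrt h}*f_i\|_2\ll\sqrt h$ and $\|P_{h^3}*f_i-f_i\|_2\ll h$. Apply \eqref{e:flat} at the scale $h^3$, and then the mixing inequality at the scale $\sqrt h$. For some $m\ll\log h/\log\eps$ we get
\[
\|\sigma^{*m}*f_i\|_2\ll h^{-\theta/4}h^{\theta/2}+h\ll h^{\theta/4}.
\]
Convolution by $\sigma$ is self-adjoint and $\|f_i\|_2\le2$, so $\|\sigma*f_i\|_2\le2\|\sigma^{*m}*f_i\|_2^{1/m}\ll\eps^{c'}$ for a fixed $c'>0$. It remains to sum over $i$.
\end{proof}

\section{Hecke returns to a thin set}

Fix $b\ge1$. In this section $K$ will be chosen large, and $L$ is large in terms of $K$. As before, $T_j=(\log L)^{6^j}$. We consider a Borel set $\cE\subset G$ such that
\begin{equation}\label{e:thin}
\|g\|\le L^b\ \text{ on }\cE,\qquad |\cE_{\exp(-T_j)}|\le\exp(-T_j^{1/4})\quad(1\le j\le K),
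\end{equation}
where $|\cdot|$ denotes Haar measure. For probability measures $\xi,\xi'$ on $\cV$, put $\ov(\xi,\xi')=\sum_v\min(\xi(v),\xi'(v))$. Our goal is the following.

\begin{proposition}[Almost invariant tensors]\label{p:cover}
There is $K=K(b)$ such that, if $\cE$ satisfies \eqref{e:thin}, there is a Borel family $(\xi_g)_{g\in\cE}$ of probability measures on $\cV$ with
\[
\ov(\gamma\xi_g,\xi_{\gamma g})\ge L^{-1/4}\qquad\text{whenever }g,\gamma g\in\cE,\ \gamma\in G_F,\ \cx(\gamma)\le L^b .
\]
\end{proposition}

For each $i\le K$, take the Voronoi partition of $\cE$ given by a maximal $\frac12e^{-T_i}$-separated subset. Let $\cQ_j$ be the common refinement of these partitions for $i\le j$. Its cells have diameter at most $e^{-T_j}$. For $r\ge1$, a ball of radius $re^{-T_j}$ meets $O_K(r^D)$ of them, and their total number is $O_K(e^{DT_j}|\cE_{\exp(-T_j)}|)$.

An \emph{edge} is a triple $(Q,\gamma,Q')$ with $Q,Q'\in\cQ_K$, $\cx(\gamma)\le L^b$ and $\gamma Q\cap Q'\ne\emptyset$. A set of edges is \emph{symmetric} if it is stable under $(Q,\gamma,Q')\mapsto(Q',\gamma^{-1},Q)$.

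\subsection{Walks in a thin set do not escape from subgroups}

\begin{lemma}\label{l:radius}
Let $\eta>0$, and let $K$ be large in terms of $b$ and $\eta$. For every nonempty symmetric set $\mathcal A$ of edges, there is a finitely supported $\Phi\ge0$ on $\cQ_K\times\cV$ with
\[
\sum_{(Q,\gamma,Q')\in\mathcal A}\ \sum_v\Phi(Q,v)\Phi(Q',\gamma v)>L^{-\eta}\sum_{(Q,\gamma,Q')\in\mathcal A}\ \sum_v\Phi(Q,v)^2 .
\]
\end{lemma}

\begin{proof}
Suppose there is no such $\Phi$. Constants may depend on $b$ and $\eta$, but depend on $K$ only where indicated. We write $\mathrm H$ for Shannon entropy and $\mathrm I$ for mutual information.

\emph{Step 1: choice of scales.} Let $(Q,s,Q')$ be a uniformly random element of $\mathcal A$. Let $I_j$ be the entropy of $s$ conditioned on the cell of $\cQ_j$ containing $Q$. The $I_j$ are non-negative and non-increasing, and $I_1\ll\log L$. So there is $1\le j<K$ with
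\[
I_j-I_{j+1}\ll(\log L)/K .
\]
Put
\[
T=T_j,\qquad\eps=e^{-T},\qquad h=e^{-T_{j+1}}=e^{-T^6},\qquad m=\Big\lceil\frac{(3D+1)T}{\eta\log L}\Big\rceil .
\]
Consider the stationary Markov chain $y_0,s_1,y_1,\dots,s_m,y_m$ on $\cQ_{j+1}$ in which each $(y_{t-1},s_t,y_t)$ is distributed as the image of $(Q,s,Q')$. It is reversible. Let $C_t\in\cQ_j$ be the cell containing $y_t$, and put $w=s_m\cdots s_1$. Left translations are isometries, so
\begin{equation}\label{e:track}
y_t\text{ lies within }O(mh)\text{ of }s_t\cdots s_1y_0,\qquad\text{and }mh\le\eps .
\end{equation}

The operator $\mathcal M\Phi(y,v)=\mathbb E[\Phi(y_1,s_1v)\mid y_0=y]$ is self-adjoint and positivity-preserving on $\ell^2(\cQ_{j+1}\times\cV)$, where $\cQ_{j+1}$ carries the stationary measure. By our assumption, applied to functions pulled back from $\cQ_{j+1}\times\cV$,
\begin{equation}\label{e:norm}
\|\mathcal M\|\le L^{-\eta}.
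\end{equation}

\emph{Step 2: the word is almost independent of the endpoints.} Write $\mathbf s=(s_1,\dots,s_m)$. By \eqref{e:track}, the cell $C_t$ is determined by $C_0,s_1,\dots,s_t$ up to $O_K(1)$ choices. The chain rule gives $\mathrm H(\mathbf s\mid C_0)\le m(I_j+O_K(1))$. The Markov property gives $\mathrm H(\mathbf s\mid y_0)\ge mI_{j+1}$. Hence $\mathrm I(w;y_0\mid C_0)\ll T/K$. Since $\mathrm H(C_m\mid w,C_0)\ll_K1$, we may also condition on $C_m$. By reversibility,
\[
\mathrm I(w;y_0\mid C_0,C_m)+\mathrm I(w;y_m\mid C_0,C_m)\ll T/K .
\]
There are $O_K(\eps^{-2D})$ pairs of cells. By Markov's inequality we can therefore fix a value $(C,C')$ of $(C_0,C_m)$, of probability at least $\eps^{3D}$, such that under the conditional law $\mathbb P$ we have
\begin{equation}\label{e:info}
\mathrm I(w;y_0)+\mathrm I(w;y_m)\ll T/K .
\end{equation}

Let $\alpha,\nu,\alpha'$ be the laws of $y_0,w,y_m$ under $\mathbb P$. Testing $\mathcal M^m$ against functions $1_C\otimes u$ and $1_{C'}\otimes u'$, we get from \eqref{e:norm} that
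\[
\|\nu\|_\cV\le\eps^{-3D}L^{-\eta m}\le\eps .
\]
Also, $\mathbb P(y,\gamma,y')\le\sqrt{\mathbb P(y,\gamma)\mathbb P(\gamma,y')}$. Summing over the support of $(y_0,w,y_m)$, and using Jensen's inequality and \eqref{e:info},
\begin{equation}\label{e:hell}
\sum_{(y,\gamma,y')}\nu(\gamma)\sqrt{\alpha(y)\alpha'(y')}\ \ge\ \mathbb E\sqrt{\frac{\alpha(y_0)\nu(w)}{\mathbb P(y_0,w)}\cdot\frac{\nu(w)\alpha'(y_m)}{\mathbb P(w,y_m)}}\ \ge\ \eps^{O(1/K)} .
\end{equation}

\emph{Step 3: a small set which does not expand.} Choose a point $g_y$ in each cell $y$. Let $C_1$ be a large constant. Let $0\le\chi\le1$ equal $1$ on $B(C_1mh)$, vanish outside $B(2C_1mh)$, and have Lipschitz constant at most $1/h$. Put
\[
f(g)=\sum_y\sqrt{\alpha(y)}\,\chi(g_y^{-1}g),\qquad f'(g)=\sum_y\sqrt{\alpha'(y)}\,\chi(g_y^{-1}g).
\]
The bumps overlap with multiplicity $O_K(m^D)$, so $\|f\|_2^2$ and $\|f'\|_2^2$ are $\gg h^D$ and $\ll_Km^{2D}h^D$. By \eqref{e:track} and \eqref{e:hell}, $\langle\nu*f,f'\rangle\gg h^D\eps^{O(1/K)}$. Let $\check\nu$ be the image of $\nu$ under inversion, and put $\sigma=\check\nu*\nu$. Since $m\le T$, we obtain
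\begin{equation}\label{e:big}
\langle\sigma*f,f\rangle=\|\nu*f\|_2^2\ge\eps^{O(1/K)}\|f\|_2^2 .
\end{equation}

We now check the hypotheses of Proposition \ref{p:exp}. We have $\|\sigma\|_\cV\le\eps$. The support of $\sigma$ has complexity at most $L^{2bm}\le\eps^{-A_1}$, where $A_1$ \emph{does not depend on $K$}. Fix $g_0\in C$. The support of $\sigma$ lies in $g_0B(O(\eps))g_0^{-1}$, and so does that of $f$ after right translation by $g_0^{-1}$. This translation does not affect \eqref{e:big}. Conjugation by $g_0$ distorts distances by at most $L^{O(1)}$, and $T\ge(\log L)^6$, so both supports lie in $B(\eps^{1/2})$.

The support of $f$ has measure $\ll_Km^D|\cE_h|\le m^D\exp(-T^{3/2})$, by \eqref{e:thin}. Finally, left translation by an element of size $h'\le\exp(-T^7)$ changes $f$ by at most $O_K((Lm)^{O(1)}h'/h)\|f\|_2\le\eps\|f\|_2$.

Proposition \ref{p:exp} therefore gives $\|\sigma*f\|_2\le\eps^c\|f\|_2$, with $c>0$ independent of $K$. This contradicts \eqref{e:big} when $K$ is large.
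\end{proof}

\subsection{Proof of Proposition \ref{p:cover}}

We round the function $\Phi$ as in the proof of Cheeger's inequality. Take $\eta=1/20$ and $\varrho=L^{-2\eta}/8$, and let $\mathcal A$ and $\Phi$ be as in Lemma \ref{l:radius}. For a cell $Q$ and an edge $e=(Q,\gamma,Q')$, put
\[
m_Q=\sum_v\Phi(Q,v)^2,\qquad o_e=\sum_v\min\big(\Phi(Q,v),\Phi(Q',\gamma v)\big)^2 .
\]
By symmetry and Cauchy--Schwarz, $\sum_{\mathcal A}o_e\ge2\varrho\sum_{\mathcal A}(m_Q+m_{Q'})>0$. Call $e$ \emph{good} if $o_e>\varrho(m_Q+m_{Q'})$. Then
\[
\sum_{e\text{ good}}\min(m_Q,m_{Q'})\ge\sum_{e\text{ good}}o_e\ge\varrho\sum_{e\in\mathcal A}\max(m_Q,m_{Q'}).
\]
Write both sides as integrals over level sets. We find $t\ge0$ such that the set $\mathcal W$ of endpoints of edges of $\mathcal A$ with $m_Q>t$ is nonempty, and the good edges with both ends in $\mathcal W$ make up a proportion at least $\varrho$ of the edges of $\mathcal A$ meeting $\mathcal W$. For $Q\in\mathcal W$ put $\xi_Q=\Phi(Q,\cdot)^2/m_Q$. These good edges satisfy
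\begin{equation}\label{e:good}
\ov(\gamma\xi_Q,\xi_{Q'})\ge\varrho .
\end{equation}
Delete all edges meeting $\mathcal W$ and repeat, until no edges remain. Assign arbitrary measures to any unused cells. This gives one family $(\xi_Q)$ for which \eqref{e:good} holds on a proportion at least $\varrho$ of $\mathcal A$.

Apply this first to the set of all edges, then to the symmetric set of edges on which \eqref{e:good} failed, and so on. There are $e^{O(T_K)}$ edges, so after $O(T_K/\varrho)$ rounds each edge satisfies \eqref{e:good} for one of the families. For the average of these families, every edge has overlap $\gg\varrho^2/T_K$, which exceeds $L^{-1/4}$ for large $L$. Finally put $\xi_g=\xi_Q$ for $g\in Q$. \qed

\section{Proof of Theorem \ref{t:tech}}

Take $\kappa\le1/2$ as in Lemma \ref{l:sparse}. Let $\cS\subset\cP(L)$ be the set of primes at which $f$ is $M$-tame, and put $\omega=L^{-1/4}$.

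\subsection{Children and sources}

Let $E^+$ be the set of points at most one step from $E$. On $E^+$ we have $\hgt\le L^{O(1)}$. Steps commute with right translation, so $\vol(E^+_r)\le L^{O(1)}\vol(E_r)$. Choose a Borel set $\cE\subset G$ of representatives for $E^+$, of norm $L^{O(1)}$. For $r\le1$ the projection $\cE_r\to X$ has multiplicity $L^{O(1)}$. Thus (T1) implies \eqref{e:thin}, for a constant $b$ which does not depend on $K$. We enlarge $b$ so that $\cx(\gamma)\le L^b$ whenever $\gamma\in\Gamma_\cS$ maps a point of $\cE$ into $\cE$ and moves $\Lambda_0$ by at most two steps. Take $K$ and $(\xi_g)$ from Proposition \ref{p:cover}.

Fix $g\in G$ and work in the Hecke orbit $\{[g,\Lambda]\}$. For $x=[g,\Lambda]\in E^+$ there is a unique $\gamma\in\Gamma_\cS$ with $\gamma\Lambda=\Lambda_0$ and $\gamma g\in\cE$. Put $\xi_x=\gamma^{-1}\xi_{\gamma g}$. Then
\begin{equation}\label{e:ov}
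\ov(\xi_x,\xi_{x'})\ge\omega\qquad\text{if $x,x'\in E^+$ are at most two steps apart.}
\end{equation}
The following notions do not depend on the choice of $g$ within $\Gamma_\cS g$.

\begin{definition}
Let $x\in E^+$ and $\fp\in\cS$. A direction $\ell$ at $x$ is \emph{bad} if
\[
\xi_x\{v:\ell\text{ is not $v$-generic}\}\ge\omega/3 .
\]
A \emph{$\fp^j$-child} of $x$ is a $\fp^j$-neighbor whose direction is not bad. A point $z$ is a \emph{$\fp^j$-source} of $x$ if $\xi_x\{v:\pa_{\fp,j}(x,v)=z\}\ge\omega/3$.
\end{definition}

By Lemma \ref{l:par} and Markov's inequality, the proportion of bad directions is $O(1/(\omega L))$. So each $x\in E^+$ has $\asymp p^{dj}$ children of type $\fp^j$. It has at most $3/\omega$ sources of that type.

\begin{lemma}\label{l:common}
Suppose that $y$ is a $\fp^j$-child of $x\in E^+$ and a $\fq^k$-child of $x'\in E^+$.
\begin{enumerate}
\item If $\fp^j=\fq^k$, then $x=x'$.
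\item If $\fp\ne\fq$, then $y$ is determined by $x$ and $x'$. Moreover, some point $z$ is both a $\fq^k$-source of $x$ and a $\fp^j$-source of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the set of $v$ such that $y$ is a $v$-generic neighbor of both $x$ and $x'$. By \eqref{e:ov}, it has mass at least $\omega/3$ for the measure $\min(\xi_x,\xi_{x'})$. In particular it is nonempty, and (1) follows from Lemma \ref{l:par}.

In (2), the three points differ only at $\fp$ and $\fq$. In these two coordinates $y=(x'_\fp,x_\fq)$. Put $z=(x_\fp,x'_\fq)$. For each $v$ in our set we have $x=\pa_{\fp,j}(y,v)$ and $x'=\pa_{\fq,k}(y,v)$. Parents are computed one prime at a time, so $z=\pa_{\fq,k}(x,v)=\pa_{\fp,j}(x',v)$.
\end{proof}

\subsection{The amplifier}

Define operators on $L^2(X)$ by
\begin{align*}
B_{\fp,j}u(x)&=1_E(x)\,p^{dj/2}\avg_{y\text{ a $\fp^j$-child of }x}u(y),\\
W_{\fp,j}u(x)&=1_E(x)\,p^{-dj/2}\sum_{z\text{ a $\fp^j$-source of }x}u(z).
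\end{align*}
The kernel of $B_{\fp,j}$ has entries $O(p^{-dj/2})$. It has $O(p^{dj})$ nonzero entries in each row, and at most one in each column by Lemma \ref{l:common}(1). Schur's test gives
\begin{equation}\label{e:diag}
\|B_{\fp,j}\|\ll1 .
\end{equation}

The sources $z$ of points $x\in E$ lie in $E^+$. Split the kernel of $W_{\fp,j}$ according to whether $x$ is a $\fp^j$-child of $z$. The part where it is has at most one entry in each row, by Lemma \ref{l:common}(1), and $O((\beta+L^{-\kappa})p^{dj})$ entries in each column, by Lemma \ref{l:sparse}. The other part has at most $3/\omega$ entries in each row, and $O(p^{dj}/(\omega L))$ in each column. Hence
\[
\|W_{\fp,j}\|^2\ll\beta+L^{-\kappa}+\omega^{-2}L^{-1}\ll\beta+L^{-\kappa}.
\]
If $\fp\ne\fq$, Lemma \ref{l:common}(2) shows that the non-negative kernel of $B_{\fp,j}B_{\fq,k}^*$ is bounded pointwise by a constant times that of $W_{\fq,k}W_{\fp,j}^*$. Therefore
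\begin{equation}\label{e:off}
\|B_{\fp,j}B_{\fq,k}^*\|\ll\beta+L^{-\kappa}\qquad(\fp\ne\fq).
\end{equation}

Now average \eqref{e:tame} over the directions which are not bad, and then over $\fp\in\cS$. This gives
\[
1_Ef=Bf,\qquad B=\frac1{|\cS|}\sum_{\fp\in\cS}\sum_{j=1}^{n+1}c_{\fp,j}B_{\fp,j}.
\]
By \eqref{e:diag} and \eqref{e:off}, $\|B\|^2=\|BB^*\|\ll M^2(|\cS|^{-1}+\beta+L^{-\kappa})$. Since $|\cS|\ge L^{1/2}$, the theorem follows. \qed

\appendix

\section{Tameness in dimension $4$}\label{app}

\begin{proposition}
If $n=4$, every Hecke--Maass cusp form of sufficiently large eigenvalue satisfies \eqref{e:R} with $A=21$.
\end{proposition}

The proof occupies the rest of this appendix. Extend $\phi$ by zero to the adelic quotient, and let $\pi$ be an irreducible constituent of the cuspidal representation that it generates. Then $\pi$ has a $K_f$-fixed vector and is trivial at the definite places. It has the Laplace eigenvalue $\lambda=9/4+r^2$ of $\phi$, and the Hecke eigenvalues of $\phi$ at all $\fp\in\cP$.

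\subsection{Transfer to $\GL_4$}

We use the weak transfer of Arthur, in the form proved for inner forms by Shin \cite[\S\S1.1, 2.5]{Shi}, whose hypothesis is established in \cite{HD}. It gives an isobaric automorphic representation
\[
\Pi=\boxplus_i\,\sigma_i\boxtimes[d_i]
\]
of $\GL_4(\mathbb A_F)$. Here the $\sigma_i$ are unitary cuspidal, and $\sigma\boxtimes[k]=\sigma|\cdot|^{(k-1)/2}\boxplus\dots\boxplus\sigma|\cdot|^{(1-k)/2}$. The infinitesimal characters of $\pi$ and $\Pi$ correspond. Outside a finite set $\Sigma$ of places, depending only on $V$ and $K_f$, the representation $\Pi$ is unramified and has the Satake parameters of $\pi$. At the indefinite place the infinitesimal character is $(\pm ir,\pm1/2)$, which forces $d_i\le2$.

We also need the arithmetic conductor of $\Pi$ to be bounded. Compare the functional equation of $L(s,\Pi)$ with that of the standard $L$-function of $\pi$, using the local factors of Lapid and Rallis \cite{LR}. This gives
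\[
\prod_{v\in\Sigma}\gamma(s,\pi_v)=\prod_{v\in\Sigma}\gamma(s,\Pi_v).
\]
By Stirling's formula, the quotient of the archimedean factors tends to $1$ in modulus as $\operatorname{Im}s\to\infty$ with $\operatorname{Re}s$ fixed. At a finite $v\in\Sigma$, the representation $\pi_v$ lies in one of finitely many Bernstein components. By multiplicativity, $\gamma(s,\pi_v)$ is then a rational function of $q_v^{-s}$ of bounded degree. On the other side, $\gamma(s,\Pi_v)$ has order $a(\Pi_v)+O(1)$ at $q_v^{-s}=0$, where $a(\Pi_v)$ is the conductor exponent. Letting $\operatorname{Im}s\to\infty$ and then $\operatorname{Re}s\to+\infty$ shows that $\sum_va(\Pi_v)\log q_v\ll1$.

Thus the $\sigma_i$ have analytic conductor $\lambda^{O(1)}$. If $\Pi$ is cuspidal, then by Kim \cite{Kim} and Henniart \cite{Hen}, $\wedge^2\Pi$ is an isobaric sum of unitary cuspidal representations, and these also have conductor $\lambda^{O(1)}$.

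\subsection{Satake parameters at most primes}

Let $\sigma$ be any of these cuspidal representations. The logarithm of $L^\Sigma(s,\sigma\times\tilde\sigma)$ has non-negative Dirichlet coefficients, and $L^\Sigma(1+1/\log\lambda,\sigma\times\tilde\sigma)\le\lambda^{O(1)}$ by \cite{Li}. Hence, for $L\le\lambda$,
\[
\sum_{\fp\in\cP(L)\setminus\Sigma}|\operatorname{tr}\sigma_\fp|^2\ll L\log\lambda ,
\]
where $\operatorname{tr}\sigma_\fp$ is the sum of the Satake parameters. So all these traces are at most $(\log\lambda)^2$ in modulus outside a set of $O(L/(\log\lambda)^3)$ primes. For $(\log\lambda)^{21}\le L\le\lambda$, this leaves more than $L^{1/2}$ primes of $\cP(L)$. Fix one of them.

The elementary symmetric functions of the Satake parameters of a unitary representation of $\GL_m$ satisfy $|e_{m-k}|=|e_k|$. For $m\le4$ they are therefore all controlled by the traces above. Thus the Satake parameters of each $\sigma_{i,\fp}$ have modulus between $1/M_0$ and $M_0$, where $M_0\asymp(\log\lambda)^2$. Note that $p\ge M_0^{10}$.

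Each Satake parameter of $\pi_\fp$ is now within a factor $M_0$, in modulus, of $1$, $p^{1/2}$ or $p^{-1/2}$. Call it \emph{large} in the second case. If $\alpha$ is large, then $\alpha/p$ is also a parameter.

\subsection{The eigenvalues of $U$}

Write the parameters as $\alpha_1^{\pm1},\alpha_2^{\pm1}$. We use two facts about degenerate principal series of $\SO_5=\mathrm{PGSp}_4$. They follow from their Jacquet modules, which are listed in \cite[Table A.3]{RoS}.
\begin{enumerate}
\item[(i)] If $\alpha_2^2=p$, then $\pi_\fp$ is a subquotient of a representation induced from a character of $\GL_1\times\SO_3$. The eigenvalues of $U$ are among $\alpha_1,\alpha_1^{-1},\alpha_2$.
\item[(ii)] If $\alpha_1\alpha_2=p$, then $\pi_\fp$ is a subquotient of a representation induced from a character of $\GL_2$. The eigenvalues of $U$ are among $\alpha_1,\alpha_2$.
\end{enumerate}
As a check on the normalization, $U$ acts on the trivial representation by $p^{3/2}$.

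Arrange that $|\alpha_2|\ge|\alpha_1|\ge1$. We claim that every eigenvalue of $U$ has modulus at least $1/M_0$. This is clear if $\alpha_2$ is not large, and it follows from (ii) if $\alpha_1\alpha_2=p$. In the remaining case $\alpha_2^2=p$, and (i) suffices unless $\alpha_1$ is also large. Then $\alpha_1^2=p$ as well. Applying (i) twice, with the roles of $\alpha_1$ and $\alpha_2$ exchanged, shows that the eigenvalues are among $\alpha_1,\alpha_2$.

By Lemma \ref{l:tame}, $\phi$ is $O((\log\lambda)^{10})$-tame at $\fp$. This proves the proposition, and completes the proof of Theorem \ref{t:main}. \qed

\begin{thebibliography}{99}

\bibitem{BdS} Y.~Benoist and N.~de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. 171 (2008).

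\bibitem{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{BISG} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017); arXiv:1503.06473.

\bibitem{Cas} W.~Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem{dFS1} A.~de Faveri and Z.~Shem-Tov, \emph{Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds}, preprint.

\bibitem{dFS2} A.~de Faveri and Z.~Shem-Tov, \emph{Mass equidistribution for lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.

\bibitem{DO} A.~J.~Di Scala and C.~Olmos, \emph{The geometry of homogeneous submanifolds of hyperbolic space}, Math. Z. 237 (2001).

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008).

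\bibitem{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem{Hen} G.~Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).

\bibitem{Hoc} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{Hua} B.~Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.

\bibitem{Kim} H.~H.~Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{LR} E.~Lapid and S.~Rallis, \emph{On the local factors of representations of classical groups}, in Automorphic representations, $L$-functions and applications: progress and prospects, de Gruyter, 2005.

\bibitem{Li} X.~Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

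\bibitem{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{Mar} S.~Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, preprint.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem{Pit} A.~Pitale, \emph{Lifting from $\widetilde{\mathrm{SL}(2)}$ to $\mathrm{GSpin}(1,4)$}, Int. Math. Res. Not. (2005).

\bibitem{RoS} B.~Roberts and R.~Schmidt, \emph{Local newforms for $\mathrm{GSp}(4)$}, Lecture Notes in Math. 1918, Springer, 2007.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{STS1} Z.~Shem-Tov and L.~Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, preprint.

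\bibitem{STS2} Z.~Shem-Tov and L.~Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.

\bibitem{Shi} S.~W.~Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).

\bibitem{SV} L.~Silberman and A.~Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007).

\bibitem{Sou} K.~Soundararajan, \emph{Quantum unique ergodicity for $\mathrm{SL}_2(\mathbb Z)\backslash\HH$}, Ann. of Math. 172 (2010).

\bibitem{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\bibitem{Tho} J.~Thorner, \emph{Effective quantum unique ergodicity for $\mathrm{PSL}_2(\mathbb Z)\backslash\HH$}, preprint (2026).

\bibitem{Zen} P.~Zenz, \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, arXiv:2612.24668.

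\end{thebibliography}

\end{document}
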